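\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sR}{\mathcal R}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\wX}{\widetilde X}
\newcommand{\wV}{\widetilde V}
\newcommand{\sHom}{\mathcal Hom}
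\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Bor}{Bor}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\re}{Re}

\title{\'Etale specialization of irregular connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To an algebraic integrable connection with arbitrary singularities, on a smooth complex variety of any dimension, we attach wildly ramified $\ell$-adic sheaves on the reductions of the variety modulo almost all primes $p$. They have the rank, the Betti numbers and the formal monodromy of the connection. They live over a separable closure of $\F_p(\tau)$, and an exponential factor $\varphi$ becomes the Artin--Schreier sheaf of $\tau\varphi$. The construction is a fully faithful tensor functor on Stokes local systems which extends Grothendieck's specialization of tame local systems. It is derived from a Riemann existence theorem: with torsion coefficients, Stokes local systems can be described in the \'etale topology.
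\end{abstract}

\maketitle

\section{Introduction}

Let $(\sE,\nabla)$ be a vector bundle with an integrable connection on a smooth connected quasi-projective complex variety $U$. If $\nabla$ is regular singular, its monodromy is defined over an $\ell$-adic ring for almost all $\ell$, is \'etale by Riemann's existence theorem, and specializes to a tame sheaf in characteristic $p$ for almost all $p$ by Grothendieck's theorem. In Deligne's analogy \cite{DMR07}, irregular singularities correspond to wild ramification. However, the monodromy has then to be replaced by Stokes data, which are defined by inequalities between real parts. We show that the same three steps can be carried out for them.

Let $X$ be a smooth projective compactification of $U$ whose boundary $D$ is a strict normal crossings divisor. In order to include ramified exponential factors, we also allow $X$ to be a root stack of such a compactification along the components of the boundary. Let $\varpi:\wX\to X$ be the real oriented blow-up of these components. For $V$ \'etale over $X$ we set $V^\circ=V\times_XU$.

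\begin{definition}\label{def:chart}
A \emph{chart} is a scheme $V$ \'etale over $X$, on which the branches of $D$ have equations $z_1,\dots,z_d$, together with functions $\varphi_0=0,\varphi_1,\dots,\varphi_m\in\sO(V^\circ)$ such that each difference $\varphi_i-\varphi_j$, $i\ne j$, is of the form $cz^{-\mu}$ with $c\in\sO(V)^\times$ and $\mu\in\mathbb N^d$. A \emph{good set of exponents} is a subsheaf of sets $\Phi\subset\sO_X(*D)/\sO_X$ such that $X$ is covered by charts on which $\Phi$ consists of the classes of the $\varphi_i$. Such a chart is \emph{centered} at $x$ if these classes are distinct at $x$.
\end{definition}

At a point of $\wX$ we write $\varphi'\le\varphi$ if $e^{\varphi-\varphi'}$ is bounded near this point.

\begin{definition}\label{def:stokes}
A \emph{Stokes local system} over a noetherian ring is a local system $M$ of finitely generated modules on $\wX$, with subsheaves $M_{\le\varphi}$ indexed by the local sections of $\Phi$, subject to the following condition. Near each point over $x\in X$ there is a decomposition $M=\bigoplus_{\varphi\in\Phi_x}M_\varphi$ such that $M_{\le\varphi}=\bigoplus_{\varphi'\le\varphi}M_{\varphi'}$ on all stalks.
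\end{definition}

If $x$ lies on $d$ branches of $D$, the $M_\varphi$ glue to a local system $\gr_\varphi M$ on the torus $\varpi^{-1}(x)$. This representation of $\Z(1)^d$ is the \emph{formal monodromy}. In a tensor product the exponents add, so $M\otimes M'$ is again a Stokes local system if the sums which occur lie in $\Phi$.

Let $\Lambda$ be the ring of integers of a finite extension of $W(\overline\F_\ell)[1/\ell]$, with uniformizer $\lambda$. We denote by $\St=\St(X,\Phi)$ the abelian category of Stokes local systems over $\Lambda$ with stalks of finite length, and by $\Loc$ the category of lisse \'etale sheaves with such stalks. For a prime $p\ne\ell$, let $K$ be the fraction field of the henselization of $\overline\F_p[\tau]$ at $0$. Its separable closure $\overline K$ is a separable closure of $\F_p(\tau)$. We fix a nontrivial character $\psi:\F_p\to\Lambda^\times$, with Artin--Schreier sheaf $\sL_\psi$.

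\begin{thm}\label{thm:main}
Let $\sC\subset\St$ be a Serre subcategory with finitely many simple objects. Then $(X,D,\Phi)$ has a model over a finitely generated ring $A\subset\C$ with the following property. For every prime $p$ and every isomorphism $\C\simeq\overline\Q_p$ mapping $A$ into $\overline\Z_p$, there is an exact $\Lambda$-linear functor
$$\spe:\sC\longrightarrow\Loc(U_{\overline K})$$
such that:
\begin{itemize}
\item[1)] $\spe$ is fully faithful, its essential image is stable under extensions, and $M$ and $\spe M$ have isomorphic stalks;
\item[2)] $\spe(M\otimes M')\simeq\spe M\otimes\spe M'$ whenever $M$, $M'$ and $M\otimes M'$ lie in $\sC$, compatibly with associativity and commutativity;
\item[3)] $H^i(\wX,M_{\le0})\simeq H^i(U_{\overline K},\spe M)$ for all $i$, functorially in $M$;
\item[4)] if $x\in X(\overline\F_p)$ and $\tilde x\in X(\overline\Z_p)$ is a lift lying on the same $d$ branches of $D$, then on the complement of $D$ in the strict henselization of $X_{\overline K}$ at $x$,
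$$\spe M\simeq\bigoplus_{\varphi\in\Phi_x}\sL_\psi(\tau\varphi)\otimes R_\varphi,$$
where $R_\varphi$ is tame and is isomorphic, as a representation of $\Z(1)^d$, to $\gr_\varphi M$ at $\tilde x$;
\item[5)] if $M$ is simple of rank $r$ and $M^{\otimes e}\in\sC$ for $1\le e\le r$, then $\spe M$ is irreducible.
\end{itemize}
\end{thm}

Isomorphisms $\C\simeq\overline\Q_p$ as in the theorem exist for almost all $p$. Combined with the theorem of Kedlaya and Mochizuki, this applies to every connection.

\begin{thm}\label{thm:conn}
Let $(\sE,\nabla)$ have rank $r$, and let $(X,\Phi)$ be given by Theorem~\ref{thm:KM} for $\bigoplus_{e\le r}\sE^{\otimes e}$. For almost all $\ell$ the Stokes local system $M$ of $\sE$ is defined over a subring of $\Lambda=W(\overline\F_\ell)$. Given such an $\ell$, for almost all $p$ it specializes to a lisse $\Lambda[1/\ell]$-sheaf $F$ of rank $r$ on $U_{\overline K}$ such that:
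\begin{itemize}
\item[1)] $\dim H^i(U_{\overline K},F)=\dim H^i_{\rm dR}(U,(\sE,\nabla))$ for all $i$;
\item[2)] $F$ has the local form of Theorem~\ref{thm:main}~\textup{4)}; in particular its Swan conductor along each component of $D$ is the irregularity of $\sE$;
\item[3)] $F$ is irreducible if $(\sE,\nabla)$ is.
\end{itemize}
\end{thm}

The proof rests on an \'etale description of Stokes local systems, given by Propositions~\ref{prop:ff} and~\ref{prop:criterion}. It has the following consequence in characteristic $0$.

\begin{thm}\label{thm:conj}
For every automorphism $\sigma$ of the field $\C$ there is a $\Lambda$-linear equivalence $\St(X,\Phi)\simeq\St(X^\sigma,\Phi^\sigma)$ which preserves the isomorphism class of the stalk, tensor products and the groups $H^i(\wX,M_{\le0})$.
\end{thm}

We proceed as follows. Multiplying the exponents by $\tau\in S^1$ deforms a Stokes local system, and with torsion coefficients this deformation is periodic (Section~\ref{sec:KM}). Locally on $X$, the resulting family has a Borel transform, which is a constructible sheaf on $V^\circ\times\A^1$. These sheaves do not glue, as the exponents are only defined modulo regular functions. The key point is that the morphisms between the Stokes local systems are nevertheless given by an algebraic formula, namely \eqref{eq:H}. In characteristic $p$ the same formula computes the morphisms between the germs at $\tau=0$ of the Fourier--Deligne transforms, so these germs do glue (Section~\ref{sec:red}). The theorems are proved in Section~\ref{sec:proofs}. Earlier work, and what we leave open, are discussed in Section~\ref{sec:remarks}.

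\section{The theorem of Kedlaya--Mochizuki and the rotation of exponents}\label{sec:KM}

The \emph{strata} of a normal crossings divisor are the connected components of the loci where a given set of branches, and no other, meet.

\begin{thm}[{\cite[Th.\,8.1.3]{Ked11}, \cite[Th.\,16.2.1]{Moc11a} for 1); \cite{Moc11b}, \cite[Ch.\,12]{Sab13} for 2)}]\label{thm:KM}\mbox{}
\begin{itemize}
\item[1)] For every $(\sE,\nabla)$ there are $X$ and a good set of exponents $\Phi$ such that the formal completion of $(\sE,\nabla)$ at each $x\in D$ is $\bigoplus_{\varphi\in\Phi_x}(\widehat\sO_x(*D),d+d\varphi)\otimes\sR_\varphi$, with $\sR_\varphi$ regular singular, possibly zero.
\item[2)] For given $(X,\Phi)$, these connections form a category equivalent to that of Stokes local systems over $\C$. Here $M$ is the sheaf of horizontal sections, and $s\in M_{\le\varphi}$ if $e^\varphi s$ has moderate growth. The monodromy of $\sR_\varphi$ is $\gr_\varphi M$, and $H^i_{\rm dR}(U,(\sE,\nabla))=H^i(\wX,M_{\le0})$.
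\end{itemize}
\end{thm}

A single root stack suffices in 1) because the ramification indices are bounded \cite[\S4.3]{ES19}. The references provide $\Phi$ in the analytic topology, so let us check that it has \'etale charts. Let $\sO^h$ be the henselian local ring at $x$, and expand the polar part of $\varphi\in\Phi_x$ along $z_a=0$ in powers of $z_a$. By the uniqueness of the Levelt--Turrittin decomposition over the function field of this branch, the coefficients are algebraic over that field. So they lie in $\sO^h/(z_a)$. Since $\sO^h/(z^\mu)$ embeds in $\prod_a\sO^h/(z_a^{\mu_a})$ and completion is faithfully flat, $\varphi$ has a representative in $\sO^h(*D)$. These representatives form a chart near $x$. By analytic continuation along the strata they give $\Phi$ on the whole chart, once the closures of strata not containing $x$ are removed.

We now set $\tau=e^{i\beta}$ and define Stokes local systems on $\wX\times\R$ as in Definition~\ref{def:stokes}, with $\varphi'\le\varphi$ meaning that $e^{\tau(\varphi-\varphi')}$ is locally bounded. If $\varphi'-\varphi=cz^{-\mu}$ has a pole at $x$, then over $x$ this is the condition
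\begin{equation}\label{eq:order}
\cos(\beta+\arg c-\mu\cdot\arg z)>0.
\end{equation}
Over $\C$ the next lemma is a case of Mochizuki's deformation \cite[\S4.5]{Moc11a}. We need it over rings.

\begin{lemma}\label{lem:rot}\mbox{}
\begin{itemize}
\item[1)] Let $M,M'$ be Stokes local systems on $\wX\times\R$ and $S$ a stratum. The higher direct images under $\varpi\times\mathrm{id}$ of $M_{\le0}$, and of the sheaf of Stokes morphisms $M\to M'$, are locally constant on $S\times\R$ in all degrees $\ge0$.
\item[2)] Restriction to $\beta=0$ is an equivalence from Stokes local systems on $\wX\times\R$ to those on $\wX$.
\end{itemize}
\end{lemma}

\begin{proof}
Over $S\times\R$ the map is a torus bundle. Locally on it, both sheaves are sums of constant sheaves and of extensions by zero of constant sheaves on open sets \eqref{eq:order}. The boundaries of these sets are submersive over $S\times\R$. So the sheaves are locally acyclic over $S\times\R$, and 1) follows by properness. It implies full faithfulness in 2).

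A Stokes local system given on a compact subset extends to a neighbourhood. By full faithfulness, it is therefore enough to extend $M$ from a torus $\varpi^{-1}(x)$ to $\varpi^{-1}(x)\times\R$. We argue by induction on the number of exponents, the case of one exponent being trivial. Since the differences are monomials up to units, the pole orders of the $\varphi\in\Phi_x$ are totally ordered. Let $\mu$ be the largest one, and group the exponents according to the value of $z^\mu\varphi$ at $x$. To give $M$ is to give a Stokes filtration indexed by these groups, and on each graded local system a Stokes filtration indexed by the corresponding group. Choose $v\in\R^d$ with $\mu\cdot v=1$. By \eqref{eq:order} the first filtration extends by pull-back under $(\arg z,\beta)\mapsto\arg z-\beta v$. The others extend by induction, after translating each group so that it contains $0$.
\end{proof}

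Translation by $2\pi$ thus defines an auto-equivalence $T$ of $\St$. Let $\St_N$ be the category of Stokes local systems of finite length on $\wX\times\R/2\pi N\Z$, that is, of objects of $\St$ with an isomorphism $T^NM\simeq M$. In particular the objects of $\St_1$ live on $\wX\times S^1$. The direct image
$$\Ind:\St_N\longrightarrow\St_1$$
identifies $\St_N$ with the category of modules over the algebra $\sA_N$, the direct image of the constant sheaf.

The ring $\Lambda/\lambda^n$ is a union of finite subrings $\Lambda_0$ over which it is free. So every automorphism of a $\Lambda$-module of finite length has finite order. Fix a finite triangulation of $\wX$ adapted to the strata and to the order. A Stokes local system is determined by a local system and by finitely many submodules of its stalks, hence is defined over some $\Lambda_0$. Over $\Lambda_0$ there are only finitely many isomorphism classes with a given stalk, and $T$ permutes them. It follows that
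\begin{equation}\label{eq:colim}
\St=\varinjlim_N\St_N .
\end{equation}

\section{Borel sheaves}\label{sec:borel}

In this section and the next one we fix $n$ and write $\Lambda$ for $\Lambda/\lambda^n$. The present section holds over the finite rings $\Lambda_0$ as well. Operations on sheaves are derived, and derived categories are regarded as $\infty$-categories so that complexes can be glued. The definitions make sense in the analytic topology, and in the \'etale topology over any base on which $\ell$ is invertible.

Let $\pi:Y\times\A^1\to Y$ be the projection and $t$ the coordinate on $\A^1$. We denote by $*$ the additive convolution with compact supports on $Y\times\A^1$, and by $\sHom^+$ the corresponding internal Hom. Let $j$ be the inclusion $V^\circ\subset V$, or its product with $\A^1$.

\begin{definition}
A \emph{Borel sheaf} on a chart $V$ is a complex $B=\sB[1]$ on $V^\circ\times\A^1$ with $\pi_*B=0$, where $\sB$ is a sheaf which is lisse on each of the disjoint graphs $t=\varphi_i$ and on the complement of their union. Its \emph{monodromy group} is that of $\sB$ on this complement.
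\end{definition}

The condition $\pi_*B=0$ implies that $\sB$ has no section supported on a graph. Borel sheaves are stable under extensions and direct summands. In the analytic setting they form an abelian category: on a fibre, the image of a morphism $\sB\to\sB'$ has no $H^0$ as a subsheaf of $\sB'$ and no $H^1$ as a quotient of $\sB$.

Let $B_1,\dots,B_e,B'$ be Borel sheaves on the same $V$, possibly for different choices of the functions $\varphi_i$. We allow $e=0$. We set
\begin{equation}\label{eq:H}
\bH(B_1,\dots,B_e;B')=\pi_!\,j_*\sHom^+(B_1*\dots*B_e,B'),
\end{equation}
a complex on $V$. The functor $\pi_!$ turns convolution into tensor product, and $j_*$ is lax monoidal as the right adjoint of $j^*$. So the composition of the $\sHom^+$ induces a composition of the $\bH$; this is a change of enrichment in the sense of \cite{GH15}. Taking sections supported on $t=0$ gives a map compatible with composition
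$$\gamma:j_*\pi_*R\sHom(B,B')\longrightarrow\bH(B;B').$$

A multilinear map $M_1\times\dots\times M_e\to M'$ between Stokes local systems on $\wV\times S^1$ is called a \emph{Stokes map} if, in local decompositions, its component from $M_{1,\varphi^{(1)}}\times\dots\times M_{e,\varphi^{(e)}}$ to $M'_{\varphi'}$ vanishes unless $\re\tau(\varphi'-\sum\varphi^{(a)})$ is locally bounded below. We also write $\varpi$ for $\wV\times S^1\to V$.

\begin{proposition}\label{prop:betti}
Let $V$ be an analytic open subset of a chart over $\C$.
\begin{itemize}
\item[1)] A Borel sheaf $B$ defines a Stokes local system $M(B)$ on $\wV\times S^1$. Its stalk at $(y,\tau)$ is the stalk of $\sB$ at $(y,-R/\tau)$ for $R\gg0$. If the chart is centered at $x$, then $\gr_\varphi M(B)$ at $x$ is the local system of vanishing cycles of $B$ along the graph of $\varphi$.
\item[2)] The complex \eqref{eq:H} lies in degrees $\ge0$, and its $H^0$ is the sheaf of Stokes maps $M(B_1)\times\dots\times M(B_e)\to M(B')$. For $e=0$ it is $\varpi_*M(B')_{\le0}$. These identifications respect composition.
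\item[3)] If the chart is centered at $x$, then $\gamma$ is an isomorphism at $x$.
\item[4)] If the chart is centered at $x$, every Stokes local system on $\wV\times S^1$ is of the form $M(B)$ over a neighbourhood of $x$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the Radon transform and the sheaves $\one_f$ of Appendix~\ref{app}.

1) Fix a point of $\wV\times S^1$. The arguments of the $\varphi_i-\varphi_j$ extend continuously to $\wV$. So there is a closed half-line $\rho=\R_{\ge0}\,\rho_0\subset\C$ such that, near this point, $\re\tau\rho_0>0$ and the lines $\varphi_i+\R\rho_0$ are disjoint. The stalk of $B*\Lambda_\rho$ at $(y,t)$ is $R\Gamma_c(t-\rho,B_y)$. A half-open interval has no cohomology with compact supports. Hence $B*\Lambda_\rho$ is the sum of the constant sheaves on the half-lines $\varphi_i+\rho$ with stalks the vanishing cycles
$$P_i=\mathrm{fib}(B_{\varphi_i}\to B_{\varphi_i-\varepsilon\rho_0})=\sB_{\varphi_i-\varepsilon\rho_0}/\sB_{\varphi_i}.$$
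Since $\Rad(\Lambda_\rho)=\one_0$ where $\re\tau\rho_0>0$, we obtain on the trace on $V^\circ\times S^1$ of a neighbourhood of our point
\begin{equation}\label{eq:split}
\Rad(B)\simeq\bigoplus_iP_i\otimes\one_{\re\tau\varphi_i}.
\end{equation}
Let $M(B)$ be the restriction of $\Rad(B)$ to $u\gg0$. By \eqref{eq:homtam}, two decompositions \eqref{eq:split} define the same Stokes filtration on it. Its stalk is $R\Gamma_c$ of $B_y$ on a closed half-plane containing all the $\varphi_i(y)$ in its interior. As $R\Gamma$ vanishes there, this is the stalk of $\sB$ at the end of the half-plane. Finally, where the numbers $f_i=\re\tau\varphi_i$ are distinct, $P_i$ is $R\Gamma_c$ of $B_y$ on the strip $f_i-\varepsilon<\re\tau t\le f_i$. So its identification with the graded piece does not depend on $\rho$.

2) and 3) Let $\Delta_R\subset\C$ be the closed disc of radius $R\ge0$. One has $\Lambda_{\Delta_R}*\Lambda_{\Delta_{R'}}=\Lambda_{\Delta_{R+R'}}$ and $\pi_!\Lambda_{\Delta_R}=\Lambda$. Thus $\pi_!=\varinjlim_R\pi_*R\sHom(\Lambda_{\Delta_R},-)$ as lax monoidal functors. Since $\Rad(\Lambda_{\Delta_R})=\one_{-R}$, Proposition~\ref{prop:radon} gives, compatibly with composition,
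\begin{gather*}
\bH(B_1,\dots,B_e;B')=\varpi_*\varinjlim_RE_R,\\
E_R=\tilde\jmath_*\sHom_{\Tam}(\Rad B_1*\dots*\Rad B_e*\one_{-R},\Rad B').
\end{gather*}
Here $\tilde\jmath$ is the inclusion of $V^\circ\times S^1$ in $\wV\times S^1$, and we used that $\varpi$ is proper. For $e=1$ the source of $\gamma$ is $\varpi_*E_0$. By \eqref{eq:split} and \eqref{eq:homtam}, $E_R$ is locally a sum of complexes
\begin{equation}\label{eq:local}
\tilde\jmath_*R\Gamma_{\{\re\tau g\ge-R\}}(C),\qquad g=\varphi'-\textstyle\sum\varphi^{(a)},
\end{equation}
where $C=R\Hom(P^{(1)}\otimes\dots\otimes P^{(e)},P')$ is constant and lies in degrees $\ge0$. The assertions on the degrees and on $H^0$ follow.

Suppose that $g=cz^{-\mu}$ has a pole at $x$. We claim that, whatever $R\ge0$, the stalk of \eqref{eq:local} at a point over $x$ is $C$ if \eqref{eq:order} holds and is $0$ otherwise. This is clear if the cosine is not zero. If it is zero, absorb $c$ into a coordinate. In a small polysector the complement of the support is then defined by $\cos(\beta-\mu\cdot\arg z)<-R|z^\mu|$. It fibres over a convex set of arguments, with nonempty fibres which are convex in the $\log|z_a|$. So it is contractible, which proves the claim. If $g=0$ the stalk is $C$ for all $R$, and if $g$ is bounded it is $C$ for large $R$. This gives the case $e=0$ of 2), and 3).

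4) Cover the compact set $\varpi^{-1}(x)$ by finitely many open sets on which $M$ is decomposed. As the chart is centered, a nonzero off-diagonal component $M_\varphi\to M_{\varphi'}$ of a transition map satisfies \eqref{eq:order} over $x$. After shrinking the cover and then $V$, it satisfies $\re\tau\varphi<\re\tau\varphi'$ wherever it is defined and nonzero. So the sheaves $\bigoplus M_\varphi\otimes\one_{\re\tau\varphi}$ glue to a sheaf $Q$ on $V^\circ\times S^1\times\R$.

The complex $\Rad'(Q)$ is, up to a shift, the direct image along $S^1$ of a sheaf which is locally a sum of constant sheaves on the sets $\re\tau(t-\varphi)\ge0$. Over a graph, or over the complement of the graphs, each of these sets is either everything or has a boundary which is submersive over the base. So the cohomology sheaves of $\Rad'(Q)$ are lisse on the graphs and on their complement. The same holds for
$$B=\mathrm{cone}\bigl(\pi^*\pi_*\Rad'(Q)\to\Rad'(Q)\bigr),$$
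and we have $\pi_*B=0$, $\Rad(B)=Q$. The computations of 1) apply to such a complex. As $Q$ is a sheaf, they show that the generic stalk of $B$ lies in degree $-1$ and its vanishing cycles in degree $0$. The only other possible cohomology sheaf is $H^0(B)$, supported on the graphs, and it vanishes because $\pi_*B=0$. Thus $B$ is a Borel sheaf and $M(B)=M$.
\end{proof}

By 2), 3) and 4), the germs at $x$ of objects of $\St_1$ are the same as the germs of Borel sheaves on a centered chart. The decomposition \eqref{eq:split} is functorial and exact in $B$. So $\St_1$ is abelian, and the underlying local system, the sheaf $M_{\le0}$ and the Borel sheaf at $x$ are exact functors of $M$. Passing to modules and using \eqref{eq:colim}, we see that $\St_N$ and $\St$ are abelian as well, and that the first two functors are exact on them.

\section{Good reduction}\label{sec:red}

\subsection{The \'etale stack of Borel sheaves}\label{sub:stack}
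Fix a finite family of charts covering $X$. For $0\le e\le3$ and members $V_0,\dots,V_e$ of the family, let $V$ be their fibre product over $X$, and consider
$$s:V^\circ\times\A^{e+1}\to V^\circ\times\A^1,\qquad(y,t_0,\dots,t_e)\mapsto(y,t_0-t_1-\dots-t_e).$$
By resolution of singularities, $s$ extends to a proper map $Z\to V\times\PP^1$, where $Z$ is smooth and contains $V^\circ\times\A^{e+1}$ as a dense open subset, and where the boundary together with the closures of the divisors $t_a=\varphi$, for $\varphi$ in the chart $V_a$, is a strict normal crossings divisor.

We choose $A$ so that $X$, the charts and these finitely many $Z$ are defined over $A$, with the same properties relative to $A$. We invert in $A$ the prime $\ell$, the orders of the root stack, the nonzero entries of the pole orders $\mu$, and the multiplicities of the fibres of the maps $Z\to\PP^1$ over $\infty$.

Let $A\subset W\subset\C$, where either $W\simeq\overline\Z_p$, or $W=\C$ and then $p=1$. Let $k$ be the residue field of $W$. Charts may now be replaced by schemes \'etale over them. For each $x\in X(k)$ we fix a chart centered at $x$, obtained from a member of our family by localizing and omitting some of the $\varphi_i$. We also fix in it a $W$-point $\tilde x$ which lifts $x$ and lies on the same branches of $D$.

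\begin{lemma}\label{lem:bc}
For Borel sheaves over $W$ and $e\le3$, the formation of $\bH$ commutes with restriction to $k$, to $\C$, and with analytification. The complex $\bH$ and its restrictions to the intersections of branches of $D$ are locally acyclic over $W$. The same holds for the source of $\gamma$. On the chart centered at $x$, the map $\gamma$ is an isomorphism at $x$.
\end{lemma}

\begin{proof}
Consider the complexes on $Z_W$ whose cohomology sheaves are lisse on the strata. These sheaves are tame, as the generic characteristic is $0$. So such complexes are locally acyclic over $W$. They are stable under tensor products, $R\sHom$, and restriction, extension by zero and direct image for unions of strata, and these operations commute with base change on $W$ (\cite[XIII, 2.1.11]{SGA7}, \cite[Th.\,finitude, App.\,1.3.3]{SGA45}). By adjunction
$$\sHom^+(B_1*\dots*B_e,B')=s_*R\sHom\bigl(\textstyle\bigotimes_a\mathrm{pr}_a^*B_a,\ \mathrm{pr}_0^!B'\bigr).$$
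Hence $j_*\sHom^+$, extended by zero to $V\times\PP^1$, is the direct image of a bounded below complex of this kind on $Z_W$. The assertions on $\bH$ follow by proper base change and Artin's comparison theorem. The complex $\pi_*R\sHom(B,B')$ has lisse cohomology sheaves on $V^\circ$ and commutes with base change for the same reason, which settles the source of $\gamma$.

Let $S$ be the intersection of the branches through $x$. The chart is centered at all points of $S$. So the cone of $\gamma$ vanishes on $S_\C$ by Proposition~\ref{prop:betti}~3), and then on $S$ by local acyclicity.
\end{proof}

If $g$ is the inclusion of the generic fibre, local acyclicity says that $\bH=g_*g^*\bH$. In particular $\bH$ lies in degrees $\ge0$. So the Borel sheaves on $V$, with morphisms $H^0(V,\bH(B;B'))$, form an ordinary category, on which $B\mapsto\bH(\,;B)$ is a functor to complexes. Let $\Bor$ be the associated stack on the \'etale site of $X_W$. It comes with sheaves of multilinear maps in at most three arguments, and each section of it has a complex $\bH(\,;-)$ obtained by gluing. Its definition is purely algebraic.

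\begin{proposition}\label{prop:ff}
The functor $B\mapsto M(B)$ induces a fully faithful functor $\Bor(X_W)\to\St_1$, which is bijective on multilinear maps in at most three arguments. The same holds over any scheme \'etale over $X_W$.
\end{proposition}

\begin{proof}
Combine $\bH=g_*g^*\bH$ with Proposition~\ref{prop:betti}~2).
\end{proof}

\begin{definition}
An object $M$ of $\St_1$ has \emph{good reduction} if for every $x\in X(k)$ there are an \'etale neighbourhood $V$ of $x$ in its centered chart, and a Borel sheaf $B$ on $V$ over $W$, such that $M\simeq M(B)$ over $V(\C)$.
\end{definition}

These neighbourhoods cover $X_W$, by properness. By Proposition~\ref{prop:ff}, the category $\sG$ of objects with good reduction is thus the category of those sections of $\Bor$ whose germ at every $x$ is a Borel sheaf on the centered chart.

\begin{proposition}\label{prop:criterion}
Let $M\in\St_1$. Assume that the monodromy group of $M$, and those of its Borel sheaves at the points $\tilde x$, have order prime to $p$. Then $M$ has good reduction. In particular $\Bor(X_\C)=\St_1$.
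\end{proposition}

If $M$ is defined over the finite ring $\Lambda_0$, all these groups embed in the automorphism group of its stalk over $\Lambda_0$, by Proposition~\ref{prop:betti}~1). So the assumption excludes only finitely many $p$.

\begin{proof}
Let $V_{(x)}$ be the strict henselization of the chart at $x$, and put $I=\prod_{q\ne p}\Z_q(1)$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, $\pi_1(V_{(x)}^\circ)=I^d$. By the same lemma and the local $1$-asphericity of smooth morphisms \cite[XV, 2.1]{SGA4}, the prime-to-$p$ fundamental group of $(V_{(x)}^\circ)_\C$ is also $I^d$. In both cases the small loops around $D$ at $\tilde x$ are topological generators.

We first extend the Borel sheaf at $\tilde x$. Let $Y$ be the complement of the graphs in $V^\circ_{(x)}\times\A^1$. It has the section $t=1$, because the chart is centered. Let $\Gamma$ be the free group which is the topological fundamental group of a fibre. By \cite[XIII, 4.3, 4.4]{SGA1}, $\pi_1(Y)$ has the quotient $\widehat\Gamma^{(p')}\rtimes I^d$, where $\widehat\Gamma^{(p')}$ is the prime-to-$p$ completion. Near $\tilde x$ the corresponding topological group is $\Gamma\rtimes\Z(1)^d$. So a local system near $\tilde x$ with monodromy of order prime to $p$ extends to $Y$. The sheaf $\sB$ is determined by this local system and, on each graph, by a sub-local system of the invariants under local monodromy. These extend too, since $\Z(1)^d$ is dense in $I^d$. The direct image under $\pi$ is lisse and commutes with base change, so it remains zero. We obtain a Borel sheaf $B$ with the same monodromy group on a connected \'etale neighbourhood $V$ of $x$, and an isomorphism $\alpha:M(B)\simeq M$ near $\tilde x$.

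The morphisms between the local systems underlying $M(B)$ and $M$ over $\{y\}\times S^1$ form a local system on $V^\circ(\C)$, whose monodromy has order prime to $p$. By the first paragraph, after shrinking $V$, $\alpha$ extends to an isomorphism of local systems on $V^\circ(\C)\times S^1$.

The set of points of $V(\C)$ over which $\alpha$ or $\alpha^{-1}$ fails to be a Stokes morphism is closed. By Lemma~\ref{lem:rot}~1) it is a union of strata. It is thus a finite union of generic fibres of connected components of intersections of branches of $D$. Such a component does not contain $x$, since it would then contain $\tilde x$. We remove these components from $V$.
\end{proof}

\begin{lemma}\label{lem:twist}
The category $\sG$ is stable under direct summands. For $N$ prime to $p$, it contains $\sA_N$ and is stable under $\otimes\,\sA_N$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bc} an idempotent is given near $x$ by an endomorphism of the Borel sheaf, whence the first assertion. Let $B_N$ be the extension by zero of $[N]_*\Lambda[1]$ from $\Gm$ to $\A^1$. Then $\Rad(B_N)=\sA_N\otimes\one_0$, so $\sA_N\in\sG$. Let $B$ be a Borel sheaf over $W$. Over a graph, or over the complement of the graphs, $B*B_N$ is the cohomology with compact supports of a tame sheaf on a line with disjoint marked sections. So its cohomology sheaves are lisse there. The same holds for the cone $B'$ of $\pi^*\pi_*(B*B_N)\to B*B_N$. Over $\C$, $\Rad(B')=\Rad(B)\otimes\sA_N$ is a sheaf. As at the end of the proof of Proposition~\ref{prop:betti}, $B'$ is therefore a Borel sheaf, and $M(B')=M(B)\otimes\sA_N$.
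\end{proof}

\subsection{The Fourier transform}
Now let $W=\overline\Z_p$. For $Y$ over $k$, let $\Four(G)=\mathrm{pr}_!(G\otimes\sL_\psi(\tau t))$, from $Y\times\A^1_t$ to $Y\times\A^1_\tau$. We recall the following from \cite[\S\S1.2, 1.3, 2.5]{Lau87}. The functor $\Four$ is an equivalence which turns convolution into tensor product. It can be computed with $\mathrm{pr}_*$ instead of $\mathrm{pr}_!$, and it commutes with inverse and direct images in $Y$. Its restriction to $\tau=0$ is $\pi_!$, and it takes the pull-backs under $\pi$ to the complexes supported on $\tau=0$. Moreover:
\begin{itemize}
\item[$(*)$] If $G$ is the extension by zero of a tame lisse sheaf $L$ on $\Gm$, then $\Four(G[1])$ is on $\Gm$ a tame lisse sheaf, functorially isomorphic to the pull-back of $L$ by $\tau\mapsto1/\tau$.
\end{itemize}

For a Borel sheaf $B$ over $W$, let $F(B)$ be the restriction of $\Four(B_k)$ to $V_k^\circ\times\Gm$. It is a sheaf in degree $0$, since on each line $\sB\otimes\sL_\psi(\tau t)$ has no punctual section and is totally wild at $\infty$. It is lisse, since the singular points stay disjoint and the Swan conductors are constant \cite{Lau81}.

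The condition $\pi_*B'=0$ says that $B'$ receives no morphism from a pull-back under $\pi$. Hence $\Four(B'_k)$ is the direct image of $F(B')$ from $\tau\ne0$. Let $J:V_k^\circ\times\Gm\to V_k\times\A^1$ be the inclusion, and $i$ the inclusion of $\tau=0$. Applying $\Four$ to \eqref{eq:H} and using Lemma~\ref{lem:bc}, we get, compatibly with composition,
\begin{equation}\label{eq:key}
\bH(B_1,\dots,B_e;B')|_{V_k}=i^*J_*R\sHom\bigl(F(B_1)\otimes\dots\otimes F(B_e),F(B')\bigr).
\end{equation}
For $x\in X(k)$, let $\Omega_x$ be the complement of $D$ and of $\tau=0$ in the strict henselization of $X_k\times\A^1$ at $(x,0)$. It maps to $U_K$.

\begin{thm}\label{thm:circle}
There is a fully faithful functor $\spe_1:\sG\to\Loc(U_K)$, bijective on multilinear maps in at most three arguments, such that $\spe_1M=F(B)$ on $\Omega_x$ if $M=M(B)$ near $x$. It has the following properties.
\begin{itemize}
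\item[1)] $H^i(\wX\times S^1,M_{\le0})=H^i(U_K,\spe_1M)$.
\item[2)] A sheaf lies in the essential image if and only if, on every $\Omega_x$, it is of the form $F(B)$ for a Borel sheaf $B$ over $W$ on the centered chart. The essential image is stable under extensions.
\item[3)] Let $x\in U(k)$. The restriction of $M$ to $\{\tilde x\}\times S^1$ and that of $\spe_1M$ to $\Omega_x$ are representations of $I$. They correspond to each other under a $\Lambda$-linear tensor auto-equivalence of the category of such representations.
\end{itemize}
\end{thm}

By 3), $\spe_1$ preserves and reflects exactness, preserves tensor products and the isomorphism class of the stalk, and takes values in sheaves which are tame along $\tau=0$.

\begin{proof}
We use proper base change for stacks \cite[VII, 2.2.11]{Gir71}: on a proper scheme over a henselian local ring, an \'etale stack with ind-finite automorphism sheaves has the same sections as its restriction to the closed fibre. If $X$ is a root stack, one applies this to the direct image on the coarse space. Thus $\Bor(X_W)$ is the category of sections of $\Bor|_{X_k}$, and $\Loc(U_K)$ is the category of sections of the stack $i^*J_*\Loc$ on $X_k$. By \eqref{eq:key}, $B\mapsto F(B)$ is a fully faithful morphism
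$$\Bor|_{X_k}\longrightarrow i^*J_*\Loc,$$
bijective on multilinear maps. This defines $\spe_1$ and gives the description of its image.

For 1), let $\bH$ be the complex on $X_W$ attached to $M$ for $e=0$. It restricts to $\varpi_*M_{\le0}$ on $X(\C)$ and to $i^*J_*\spe_1M$ on $X_k$. It is locally acyclic and $X_W$ is proper, so these restrictions have the same cohomology.

Let $F$ be an extension of $\spe_1M$ by $\spe_1M'$, with $M=M(B)$ and $M'=M(B')$ near $x$. By \eqref{eq:key} its class on $\Omega_x$ lies in $H^1(\bH(B;B'))_x$. By Lemma~\ref{lem:bc} this class comes, through $\gamma$, from an extension $B''$ of $B$ by $B'$ over $W$. Under $\Four$ the map $\gamma$ is the restriction to the germ at $\tau=0$. So $F\simeq F(B'')$ on $\Omega_x$, which completes 2).

If $x\in U(k)$, the centered chart has the single function $0$. The germs of Borel sheaves are then the extensions by zero of the representations of $\pi_1(\mathbb G_{m,W})=I$. On them, $B\mapsto M(B)$ and $B\mapsto F(B)$ are equivalences onto the representations of $I$, by Proposition~\ref{prop:betti}~1) and $(*)$. The complexes $\bH$ are pulled back from $W$ and locally acyclic, hence constant. So both equivalences are bijective on multilinear maps. A tensor product is universal for such maps, and 3) follows.
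\end{proof}

\begin{proposition}\label{prop:formal}
For $M\in\sG$, the sheaf $\spe_1M$ has on $U_{\overline K}$ the local form of Theorem~\ref{thm:main}~\textup{4)}, with $\gr_\varphi M$ taken at $\beta=0$.
\end{proposition}

\begin{proof}
Let $M=M(B)$ near $x$, and let $\eta$ be the geometric generic point of the $\tau$-line. The fundamental group of the complement of $D$ in the strict henselization at $(x,\eta)$ maps onto $I^d$. Let $P$ be the kernel.

For a complex on $V^\circ\times\A^1$, pull back to the Kummer cover $V^\circ[z_1^{1/N},\dots,z_d^{1/N}]$, take the direct image to $V\times\A^1$, restrict to $\{x\}\times\A^1$, and pass to the limit over $N$ prime to $p$. This functor $\Psi_x$ carries an action of $I^d$ and commutes with $\Four$. For a lisse sheaf on $V^\circ_k\times\Gm$, the stalk of $H^0\Psi_x$ at $\eta$ is the module of $P$-invariants.

Fix $\varphi\in\Phi_x$ and translate $t$ by $\varphi$, so that its graph becomes $t=0$. This multiplies $F(B)$ by $\sL_\psi(-\tau\varphi)$. As the chart is centered, the closures of the other graphs now miss $\{x\}\times\A^1$. Near this line $\sB$ is therefore lisse and tame on the strata of the normal crossings divisor $D\cup\{t=0\}$ which lie over $V^\circ$. It follows that $\Psi_x\sB$ is a sheaf, whose stalks at $t=0$ and at $t\ne0$ are those of $\sB$ on the graph and off it. It is the special fibre of the sheaf obtained in the same way along $\tilde x$, so it is tame on $\Gm$. Its quotient by the constant subsheaf generated by the stalk at $0$ is the extension by zero of the vanishing cycles. By $(*)$ and Proposition~\ref{prop:betti}~1),
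$$\bigl(F(B)\otimes\sL_\psi(-\tau\varphi)\bigr)^P\simeq\gr_\varphi M$$
as representations of $\Z(1)^d$. The characters $\sL_\psi(\tau\varphi)$ of $P$ are distinct, because the nonzero pole orders of the differences are prime to $p$. So the corresponding eigenmodules are in direct sum. Their lengths add up to the length of the stalk of $M$, which is that of $F(B)$.
\end{proof}

Put $K_N=K(\tau^{1/N})$, and let $K^{\rm t}$ be the union of the $K_N$ for $N$ prime to $p$.

\begin{proposition}\label{prop:tame}
For $F,F'$ in the image of $\spe_1$, the groups $\Ext^i(F,F')$ are the same on $U_{K^{\rm t}}$ and on $U_{\overline K}$.
\end{proposition}

\begin{proof}
By proper base change it suffices to show that the wild inertia of $K$ acts trivially on the nearby cycles of $j_*R\sHom(F,F')$ at $\tau=0$. Locally this complex is the restriction to $\tau\neq0$ of $\Four(G)$, with $G=j_*\sHom^+(B,B')$ on $V_k\times\A^1$.

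The nearby cycles of $G$ at $t=\infty$ are tame. Indeed $G$ is a proper direct image from $Z_k$, as in Lemma~\ref{lem:bc}. By d\'evissage we are reduced to the direct image of a tame lisse sheaf from a stratum of $Z_k$. The closure of this stratum is log smooth over $\PP^1$ near $\infty$, as the multiplicities are prime to $p$. In this situation nearby cycles are tame \cite[Th.\,3.2]{Nak98}.

Compute $\Four(G)$ by taking the direct image of $G\otimes\sL_\psi(\tau t)$ to $V_k\times\PP^1\times\A^1$ and then along $\PP^1$. Over $t\ne\infty$ this complex is locally acyclic over the $\tau$-line. So at a point $y\in V(k)$, the wild part of the nearby cycles of $\Four(G)$ is the wild part of the nearby cycles upstairs at $(y,\infty,0)$. We compute the latter by first taking the direct image under the map of strict henselizations
$$(V_k\times\PP^1\times\A^1)_{(y,\infty,0)}\longrightarrow(\PP^1\times\A^1)_{(\infty,0)}.$$
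For a morphism to a smooth curve, here $V_k\times\PP^1\to\PP^1$, the direct images under such local maps commute with every base change (\cite{Org06}, \cite[\S1]{Ill17}). Over $t\ne\infty$ we thus obtain $\sL_\psi(\tau t)$ tensored with the pull-back of the nearby cycles of $G$ at $(y,\infty)$. The cohomology modules of these nearby cycles are tame, so they extend to tame lisse sheaves on $\Gm$. This reduces us to the case where $V_k$ is a point and $G$ is as in $(*)$, where the wild part is zero.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:conn} and \ref{thm:conj}}\label{sec:proofs}

\subsection{Removing the circle}\label{sub:remove}
In this subsection $N$ is prime to $p$. The sheaf $\spe_1\sA_N=F(B_N)$ is pulled back from $K$ and is tame. By Theorem~\ref{thm:circle}~3) it is a commutative $\Z/N$-Galois algebra over $\Lambda/\lambda^n$. This ring is strictly henselian, so the algebra is that of functions on a set of $N$ elements. The group $I$ acts transitively on this set, since the invariants are the constants by full faithfulness. Hence $\spe_1\sA_N$ is isomorphic, as an algebra, to the direct image of the constant sheaf from $K_N$. The isomorphisms form a nonempty finite set which does not depend on $n$. We choose them compatibly for all $N$.

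Let $\sG_N\subset\St_N$ consist of the $M$ with $\Ind M\in\sG$. Passing to modules over $\sA_N$, we get a fully faithful functor
$$\spe_N:\sG_N\longrightarrow\Loc(U_{K_N}).$$
Its essential image consists of the sheaves whose direct image to $U_K$ lies in the image of $\spe_1$. For $N\mid N'$, the pull-back from $\St_N$ to $\St_{N'}$ is $\otimes_{\sA_N}\sA_{N'}$, which is a direct summand of $\otimes\,\sA_{N'}$. By Lemma~\ref{lem:twist} it maps $\sG_N$ to $\sG_{N'}$, and by Theorem~\ref{thm:circle}~3) it corresponds to the base change from $K_N$ to $K_{N'}$. All constructions commute with restriction of scalars from $\Lambda/\lambda^n$ to $\Lambda/\lambda^{n+1}$. So we let $n$ vary again, and obtain
$$\spe:\sG_\infty=\varinjlim_N\sG_N\longrightarrow\Loc(U_{\overline K}).$$

The monodromy along the circle of an object of $\sG_N$ has order prime to $p$. So every morphism, or multilinear Stokes map, between the underlying objects of $\St$ is defined in some $\sG_{N'}$. In particular $\sG_\infty$ is a full subcategory of $\St$.

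By Theorem~\ref{thm:circle} and Proposition~\ref{prop:tame}, $\spe$ preserves and reflects exactness and has property 1) of Theorem~\ref{thm:main} on $\sG_\infty$. It has property 2), as one sees by applying Theorem~\ref{thm:circle} to $\sA_N$-multilinear maps.

For 4), let $M\in\sG_N$. The restriction of $\spe_1\Ind M$ to $U_{\overline K}$ is the sum of $N$ Galois conjugates of $\spe M$. So $\spe M$ has a decomposition of the required form, by Proposition~\ref{prop:formal}. The Galois group of $K$ fixes $x$, $\tau\varphi$ and the roots of unity, so all conjugates have the same $R_\varphi$. Therefore $R_\varphi^{\oplus N}\simeq\gr_\varphi\Ind M=(\gr_\varphi M)^{\oplus N}$, and we conclude by the Krull--Schmidt theorem.

Finally, Theorem~\ref{thm:circle}~1) and Proposition~\ref{prop:tame} give
$$H^i(U_{\overline K},\spe M)=\varinjlim_NH^i(\wX\times\R/2\pi N\Z,M_{\le0}).$$
By Lemma~\ref{lem:rot}~1), the $N$-th term is an extension of the invariants of $T^N$ in $H^i(\wX,M_{\le0})$ by its coinvariants in $H^{i-1}(\wX,M_{\le0})$. Suppose that some $T^N$ acts trivially on this cohomology. The transition maps on the coinvariants are then multiplications by $N'/N$, so they vanish in the limit because $\ell\ne p$. Thus 3) holds for such $M$.

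\subsection{Proof of Theorem \ref{thm:main}}
Let $S_1,\dots,S_m$ be the simple objects of $\sC$. The modules $H^*(\wX,(S_i)_{\le0})$ have finite length. So do the $\Ext^1_{\St}(S_i,S_j)$: an extension gives an extension of local systems, and if the latter splits, the filtrations are described by finitely many linear maps. By \eqref{eq:colim} there is $N_0$ such that the $S_i$ lift to $\St_{N_0}$ and $T^{N_0}$ acts trivially on all these modules. We enlarge the ring $A$ of \S\ref{sub:stack} by inverting $N_0$, and the orders of the monodromy groups attached to the $\Ind S_i$ in Proposition~\ref{prop:criterion}.

We claim that every $M\in\sC$ lifts, for some $N=N_0\ell^a$, to an object of $\St_N$ which is a successive extension of the $S_i$. By induction, $M$ is an extension of two objects $M'',M'$ which are lifted in this way. Then $T^N$ acts unipotently on $\Ext^1_{\St}(M'',M')$, so it acts trivially after $a$ is increased. It then fixes the class of $M$, which proves the claim.

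The regular representation of $\Z/\ell^a$ is unipotent modulo $\lambda$. So $\Ind M$ is a successive extension of the objects $\Ind S_i$ induced from $\St_{N_0}$. Its monodromy groups are therefore extensions of groups of order prime to $p$ by $\ell$-groups. By Proposition~\ref{prop:criterion}, $\sC\subset\sG_\infty$. Moreover $T^N$ is unipotent on $H^*(\wX,M_{\le0})$, so its order is a power of $\ell$. As $\sC$ is stable under extensions, 1)--4) follow from \S\ref{sub:remove}.

It remains to prove 5). A simple object is killed by $\lambda$, so we work over the residue field. Suppose that $F=\spe M$ has a lisse subsheaf $F'$ of rank $e$, with $0<e<r$. Antisymmetrization embeds $L=\det F'$ in $F^{\otimes e}=\spe(M^{\otimes e})$. At a point of $U(k)$ the Galois group acts on the stalk of $\spe_NM$ through a finite tame quotient. So $F'$ and $L$ are defined over $K_N$ for a suitable $N$ prime to $p$.

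Let $x\in X(k)$. By 4) there is $\varphi\in\Phi_x$ such that $L\otimes\sL_\psi(-\tau\varphi)$ is tame along the branches of $D$ through $x$. It is also tame along $\tau=0$. By Abhyankar's lemma it is a Kummer character on $\Omega_x\otimes_KK_N$. The direct image of $L$ to $\Omega_x$ is thus the tensor product of $\sL_\psi(\tau\varphi)$, of a Kummer character in $z$, and of a tame sheaf on $\Gm$. By $(*)$ it is $F(B)$, for a Borel sheaf $B$ over $W$ which is singular only along the graph of $\varphi$. By Theorem~\ref{thm:circle}~2), $L=\spe Q$ for a subobject $Q\subset M^{\otimes e}$ of rank one.

The object $M\otimes Q\subset M^{\otimes(e+1)}$ is simple. The exterior product with the first factor is given by an integral combination of permutations, and so defines a morphism $M\otimes Q\to M^{\otimes(e+1)}$. This morphism is zero or injective. But its image under $\spe$ has kernel $F'\otimes L$, a contradiction.\qed

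\subsection{Proof of Theorem \ref{thm:conn}}
The Stokes local system $M$ of $\sE$ is defined over a finitely generated ring $R\subset\C$, with free summands $M_\varphi$. The cohomology of $M_{\le0}$ is computed by a finite complex of finite free $R$-modules, compatibly with base change. After localizing $R$ we may assume that this cohomology is free. A subobject of a geometric fibre of $M$ is given by finitely many subspaces subject to algebraic conditions. So the locus in $\operatorname{Spec}R$ where the geometric fibre is simple is constructible, and if $\sE$ is irreducible we may assume that it is everything.

For almost all $\ell$, $R$ embeds in $\Lambda=W(\overline\F_\ell)$. Apply Theorem~\ref{thm:main} to the Serre subcategory generated by the $(M\otimes_R\overline\F_\ell)^{\otimes e}$, $e\le r$. By exactness the sheaves $\spe(M\otimes_R\Lambda/\ell^n)$ form a lisse $\Lambda$-sheaf, free of rank $r$. Let $F$ be obtained from it by inverting $\ell$. Assertion 1) follows from Theorem~\ref{thm:main}~3) and Theorem~\ref{thm:KM} by passing to the limit. Assertion 3) follows from Theorem~\ref{thm:main}~5).

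For 2), the decompositions by the characters $\sL_\psi(\tau\varphi)$ are canonical, so they pass to the limit. The isomorphisms $R_\varphi\simeq\gr_\varphi M$ modulo $\ell^n$ can be chosen compatibly, since the modules of morphisms have finite length and so satisfy the Mittag-Leffler condition. Finally the Swan conductor of $\sL_\psi(\tau\varphi)$ along a branch is the pole order of $\varphi$, as this order is zero or prime to $p$.\qed

\subsection{Proof of Theorem \ref{thm:conj}}
Take $W=\C$. By Proposition~\ref{prop:criterion}, $\St_1=\Bor(X)$. The right-hand side, its multilinear maps and the complexes $\bH(\,;-)$ are defined in the \'etale topology. So $\sigma$ induces an equivalence $\St_1(X,\Phi)\simeq\St_1(X^\sigma,\Phi^\sigma)$ which preserves cohomology. It preserves stalks and tensor products, as in Theorem~\ref{thm:circle}~3). By the argument of \S\ref{sub:remove}, now for all $N$, it maps the algebras $\sA_N$ to isomorphic algebras and induces compatible equivalences on the $\St_N$. We conclude by \eqref{eq:colim}. The cohomology is recovered as at the end of \S\ref{sub:remove}, since $T^N$ acts on it with finite order.\qed

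\section{Remarks}\label{sec:remarks}

\subsection{The regular case and Grothendieck's theorem}
If $\Phi=0$, one can take $M$ constant along the circle, and $\spe$ is the usual specialization of local systems followed by the base change to $\overline K$. This passage to characteristic $p$ through torsion coefficients is the one used in \cite[\S6]{BBD82} and by Drinfeld \cite{Dri01}. Grothendieck's theorem also says that every tame sheaf lifts to characteristic $0$. We do not prove the analogous statement for all sheaves with the local form of Theorem~\ref{thm:main}~4). The sheaves which we can lift are those of Theorem~\ref{thm:circle}~2).

\subsection{Earlier work}
The good lattices of \cite{ES19} and the boundedness theorem of \cite{Moc26} are finiteness results which stay on the de Rham side of Deligne's analogy. The general comparisons between the two sides that we know of start from a regular or tame object given globally on $U\times\A^1$, and take its Fourier transform in each theory. They go back to Katz \cite{Kat90}, and lead to the exponential sheaves and motives of \cite{KS11}, \cite{FJ}, \cite{GPL22} and \cite{Vir26}. Theorem~\ref{thm:conn} needs no such presentation.

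The topological tools are not new. Over a point, the correspondence between Stokes structures of exponential type and sheaves on $\C$ without cohomology is in \cite{Mal91} and \cite{KKP08}. The Radon transform is due to Tamarkin \cite{Tam18} and Gao \cite{Gao17}. The limit over $R$ in Proposition~\ref{prop:betti} is the formula of D'Agnolo and Kashiwara \cite{DK16} for the morphisms of enhanced ind-sheaves. What we add is that, after averaging over the circle, this limit becomes the algebraic expression \eqref{eq:H}, and that it can be reduced modulo $p$ and glued.

\subsection{Deformations}
Let $M\in\sC$ be killed by $\lambda$. By Theorem~\ref{thm:main}~1), $\spe$ identifies the deformations of $M$ over artinian local $\Lambda$-algebras with residue field $\overline\F_\ell$ with those of $\spe M$. Indeed such deformations are successive extensions endowed with an action of the algebra, and flatness is read off from lengths. So the deformation space of the wild sheaf $\spe M$ is the formal neighbourhood of $M$ in the moduli of Stokes data. Note that one prime $p$ serves for all these deformations.

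\subsection{Finite fields}
For $M\in\sC$, the sheaf $\spe M$ is defined over a finite extension of $\F_p(\tau)$. It spreads out to the product of the reduction of $U$ with a curve over a finite field. Restriction to almost any closed point of this curve gives a lisse sheaf over a finite field with the same cohomology, and $\tau$ becomes the choice of an additive character. We do not know whether one can always specialize at $\tau=1$.

\appendix
\section{A reminder on the Radon transform}\label{app}

We recall what is used from \cite{Tam18} and \cite{Gao17}, with the proofs, which work over any noetherian ring $\Lambda$. Let $Y$ be a manifold and $u$ the coordinate on $\R$. For a continuous function $f$ on $Y$, let $\one_f$ be the constant sheaf on the closed subset $\{u\ge f\}$ of $Y\times\R$. Then $\one_f*\one_g=\one_{f+g}$. Let $\Tam(Y)\subset D(Y\times\R)$ consist of the $Q$ such that $Q*\one_0\to Q$ is an isomorphism. It is symmetric monoidal with unit $\one_0$. We write $\sHom_{\Tam}$ for the direct image of $R\sHom$ to $Y$.

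If $P$ is a bounded above complex of finitely generated modules and $P'$ is a module, then
\begin{equation}\label{eq:homtam}
\sHom_{\Tam}(P\otimes\one_f,P'\otimes\one_g)=R\Gamma_{\{f\le g\}}\bigl(R\Hom(P,P')_Y\bigr).
\end{equation}
Indeed we may take $P=\Lambda$. Complexes constant along $\R$ receive no morphism from $\one_f$, and modulo these $P'\otimes\one_g$ is $R\Gamma_{\{u\le g\}}P'[1]$. One concludes by Verdier duality along $\R$, since the direct image of $\Lambda_{\{f\le u\le g\}}$ is $\Lambda_{\{f\le g\}}$.

Let $\Rad:D(Y\times\C)\to\Tam(Y\times S^1)$ be the pull-back to $Y\times S^1\times\C$, followed by the direct image with proper supports under $t\mapsto\re\tau t$ and by $*\,\one_0$. It is symmetric monoidal and kills $\pi^*D(Y)$. Let $\Rad'$ be the pull-back under the same map, followed by the direct image along $S^1$ and a shift. On stalks,
$$\Rad(B)_{y,\tau,u}=R\Gamma_c(\{\re\tau t\le u\},B_y),\qquad\Rad'(Q)_{y,t}=R\Gamma(S^1,Q_{y,\tau,\re\tau t})[1].$$

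\begin{proposition}\label{prop:radon}
The functors $\Rad$ and $\Rad'$ are inverse equivalences between $D(Y\times\C)/\pi^*D(Y)$ and $\Tam(Y\times S^1)$. In particular, if $\pi_*B'=0$, then $R\Hom(B,B')=R\Hom(\Rad B,\Rad B')$ for every $B$.
\end{proposition}

\begin{proof}
The functor $\Rad'\Rad$ is the convolution with the complex whose stalk at $t$ is $R\Gamma(\{\tau:\re\tau t\ge0\},\Lambda)[1]$. This complex receives a map from $\Lambda_\C[1]$ whose cone is the skyscraper sheaf at $0$. So $\Rad'\Rad$ is the identity modulo $\pi^*D(Y)$.

The kernel of $\Rad\Rad'$ has at $(\tau,u,\tau',u')$ the stalk
$$R\Gamma_c(\{t:u\le\re\tau t,\ \re\tau't\le u'\},\Lambda)[1].$$
For $\tau\ne\tau'$ this set is a closed half-plane or a closed sector, and the stalk is zero. For $\tau=\tau'$ it is a closed strip if $u\le u'$ and is empty otherwise. So the kernel is the constant sheaf on $\{\tau=\tau',\ u\le u'\}$, which acts as the identity on $\Tam(Y\times S^1)$. The last assertion holds because $B'$ is right orthogonal to $\pi^*D(Y)$.
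\end{proof}

\end{document}
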